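\documentclass[a4paper]{amsart}
\usepackage{amssymb, stmaryrd, hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\sgn}{\mathrm{sgn}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
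\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Density and non-density of classical points]{Density and non-density of classical points in eigenvarieties for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loeffler showed that the classical points of the eigenvariety for $\GL_1$ are Zariski-dense in its formal model, although they need not be dense in the rigid space. We find their rigid closure over every number field, and describe the formal closure of an arbitrary set of classical points.

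Our main result is that formal density fails in higher rank. Let $K$ be a CM field and $n \ge 2$, or a totally real field and $n \ge 3$. For all but finitely many $p$, the ordinary eigenvariety for $\PGL_n/K$ has, at some tame level, a non-Eisenstein component of at least the expected dimension in which the classical points are not formally dense (Theorem \ref{main}). For every imaginary quadratic field and every $p$, there are infinitely many Hida families with only finitely many classical points (Theorem \ref{curves}). The previously known examples were individual ones, verified by computer.
\end{abstract}

\maketitle

\section{Zariski closures in character spaces}

Fix a prime $p$ and an isomorphism $\mathbb{C} \cong \Qpbar$. Throughout, $E$ is a finite extension of $\QQ_p$ with ring of integers $\cO$, and we enlarge it whenever convenient. By a point of a finite $\cO\llbracket T_1, \dots, T_d \rrbracket$-algebra we mean a $\Qpbar$-valued point. As in \cite[\S 1]{Loe}, the set of points has a \emph{formal Zariski topology}, defined by ideals (over finite extensions of $E$), and a finer \emph{rigid Zariski topology}, defined by analytic subvarieties of the generic fibre. Topological terms refer to the formal topology unless we say otherwise.

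Let $\cW = \widehat{G}$ be the space of continuous characters of a group $G \cong \ZZ_p^d$. A \emph{subtorus} is the character space of a torsion-free quotient of $G$. A subtorus is a direct factor of $\cW$, and its torsion points are dense in it.

\begin{proposition}\label{closure}
Let $\cY \subseteq \cW$ be a subtorus and $\cA$ a subset of $\cY(E)$. Let $\kappa : X \to \cW$ be a finite morphism with $X$ irreducible, and $\phi : X \to \cW/\cY$ the induced map. Call $x$ \emph{special} if $\kappa(x) \in \cA \cdot \cW_\tors$, and suppose that the special points are dense in $X$.
\begin{enumerate}
\item The image $\phi(X)$ is a torsion translate of a subtorus, of dimension $e$ say.
\item Every non-empty fibre of $\phi$ over a torsion point has pure codimension $e$ in $X$, and the special points are dense in it.
\item If $\dim \cY = 1$, then $\kappa(X)$ is a translate of a subtorus.
\end{enumerate}
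\end{proposition}

\begin{proof}
The first step is the Galois argument used by Serban \cite[\S 2]{Ser2}. Put $V = \kappa(X)$, and let $\cT$ be the largest subtorus with $\cT V = V$. Bars denote images in $\cW/\cT$, so $V \cong \cT \times \bar V$. An infinite group of torsion points contains the torsion of a non-trivial subtorus, so only finitely many torsion points stabilise $\bar V$. Choose $k$ such that no point of exact order $p^k$ does so. We may assume that $\bar V$ is defined over $E$.

Suppose $\bar a \zeta \in \bar V$, with $a \in \cA$ and $\zeta$ of order $p^N$. If $N$ is large, some element of $\Gal(\Qpbar/E)$ raises $p$-power roots of unity to the power $1 + p^{N-k}$. Hence $\bar a \zeta$ lies in the union of the sets $\bar V \cap \xi^{-1} \bar V$ with $\xi$ of order $p^k$, which is a proper closed subset of $\bar V$. As $\bar V$ is irreducible, there is therefore a single torsion point $\varepsilon \in \cW$ such that $\bar V \cap \bar\varepsilon \bar\cA$ is dense in $\bar V$.

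In particular $\bar V \subseteq \bar\varepsilon \bar\cY$. This proves (3), and shows that $\phi(X)$ is the image of $\varepsilon\cT$, which proves (1).

The set $V \cap \varepsilon\cY$ is the preimage of $\bar V$ under $\varepsilon\cY \to \bar\varepsilon\bar\cY$. Up to translation, this map is a projection along a subtorus followed by an isogeny. So $V \cap \varepsilon\cY$ has pure dimension $\dim \bar V + \dim(\cY \cap \cT) = \dim V - e$, and $(V \cap \varepsilon\cA)(\cY \cap \cT)_\tors$ is dense in it. The other non-empty fibres of $V$ over torsion points are translates of this one by torsion points of $\cT$. This proves (2) for $V$. A fibre of $\phi$ is locally cut out in $X$ by $e$ equations. Each of its components thus has dimension at least $\dim V - e$, and maps finitely onto a component of the corresponding fibre of $V$. This proves (2) for $X$.
\end{proof}

\section{Algebraic points for \texorpdfstring{$\GL_1$}{GL(1)}}

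Let $K$ be any number field, with $r_2$ complex places and Leopoldt defect $\delta$ at $p$. Let $\cE(U)$ be the eigenvariety for $\GL_1/K$ of tame level $U$ \cite[\S 2]{Loe}. It is the character space of a quotient of the id\`ele class group which is the product of a group $G \cong \ZZ_p^{1 + r_2 + \delta}$ and a finite group. Its \emph{classical} points are those attached to algebraic Gr\"ossencharacters. Let $K_0$ be the largest subfield of $K$ which is totally real or CM, and let $s$ be the number of complex places of $K_0$.

\begin{theorem}\label{gl1}
There is a subtorus $\cY \subseteq \cE(U)$ of dimension $1 + s$ with the following properties.
\begin{enumerate}
\item The rigid closure of the classical points is $\cY \cdot \cE(U)_\tors$. It is the whole eigenvariety if and only if $K = K_0$ and $\delta = 0$.
\item Let $X$ be an irreducible component of the formal closure of any set of classical points. Its image in $\cE(U)/\cY$ is a torsion translate of a subtorus. If this has dimension $e$, the classical points of $X$ lie in a rigid subvariety of codimension $e$ in $X$.
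\item If $K$ has no CM subfield, the sets $X$ arising in \textup{(2)} are exactly the translates of subtori by classical points.
\end{enumerate}
\end{theorem}

\begin{proof}
Near the identity of $(\cO_K \otimes \ZZ_p)^\times$, a classical point has the form $\prod_\sigma \sigma^{n_\sigma}$. By Weil \cite{Wei}, the tuples which occur have finite index in the lattice of tuples such that $n_\sigma$ depends only on $\sigma|_{K_0}$ and $n_\sigma + n_{\bar\sigma}$ is independent of $\sigma$. This lattice is Galois-stable of rank $1 + s$. The classical points thus form a group $\cA \times \cE(U)_\tors$, with $\cA \subseteq \widehat G(E)$ free of rank $1 + s$.

The homomorphisms $\log a : G \to \Qpbar$, for $a \in \cA$, span a Galois-stable space of dimension $1 + s$. So their common kernel $N$ is saturated of corank $1 + s$. Put $\cY = \widehat{G/N}$. After multiplying a basis of $\cA$ by torsion points, we have $\cA \subseteq \cY$. The equations $\log \chi(g) = 0$ for $g \in N$ cut out $\cY \cdot \cE(U)_\tors$, which is therefore rigid-closed. In logarithmic coordinates near $1$, the set $\cA$ contains a lattice spanning the Lie algebra of $\cY$, so it is rigid-dense in $\cY$. Since $s = r_2$ exactly when $K = K_0$, we obtain (1). The rest follows from Proposition \ref{closure} and the density of torsion points in subtori.
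\end{proof}

The main theorem of \cite{Loe} is the case in which $s = 0$ and $X$ is a component of $\cE(U)$. Part (1) is a direct extension of Loeffler's argument.

\section{The ordinary eigenvariety for \texorpdfstring{$\GL_n$}{GL(n)}}

From now on $K$ is totally real or CM, $F$ is its maximal totally real subfield, and $n \ge 2$. To remove the trivial deformations given by twisting, we work with $G = \PGL_n$ over $K$. Let $T$ be the diagonal torus, $K_p = K \otimes \QQ_p$, and $T_r \subseteq T(K_p)$ the principal congruence subgroup of level $p^r$.

Let $K_\infty$ be the product of the groups $\mathrm{PO}(n)$ or $\mathrm{PU}(n)$ over the infinite places. A \emph{sign} is a character of $K_\infty/K_\infty^\circ$. There is only one sign unless $K$ is totally real and $n$ is even. We call this the \emph{even case}, and write $\sgn$ for the sign which is non-trivial at every place.

For an ideal $\fn$ prime to $p$, let $U_0(\fn)$ be the tame level defined by the integral matrices with last row $\equiv (0, \dots, 0, *) \bmod \fn$. Let $J_r \subseteq G(K_p)$ be defined by the integral matrices with $g_{ii} \equiv 1 \bmod p^r$ and $g_{ij} \equiv 0 \bmod p^{r(i-j)}$ for $i > j$. Fix $b$ so large that $J_b$ is neat. For $r \ge b$ put
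\[ X(\fn, r) = G(K) \backslash G(\mathbb{A}_K) / U_0(\fn) J_r K_\infty^\circ, \qquad \Lambda_r = (\cO/p^r)[T_b/T_r]. \]
Let $\Lambda = \cO\llbracket T_b \rrbracket$ and $\cW = \widehat{T_b}$. Hida theory (\cite{Hid}, \cite[\S 6]{KT}, \cite[\S 5.2]{ACC}) provides a perfect complex $C(\fn)$ of $\Lambda$-modules with
\[ C(\fn) \otimes^L_\Lambda \Lambda_r \cong R\Gamma(X(\fn, r), \cO/p^r)^{\mathrm{ord}}. \]
(These references use the matrices which are upper unipotent modulo $p^r$. The ordinary parts agree, since that group and $J_r$ have Iwahori decompositions with the same upper triangular part.) The complex has commuting actions of the spherical operators $T_{v,i}$ and of operators $\langle t \rangle$, for $t \in T(K_p)$, which extend the $\Lambda$-action.

\begin{definition}
Let $\TT(\fn)$ be the $\Lambda$-algebra of endomorphisms of $H^*(C(\fn))$ generated by the $\langle t \rangle$, and the $T_{v,i}$ for $v$ prime to $p \cdot N\fn \cdot \operatorname{disc} K$. The \emph{ordinary eigenvariety} $\cE(\fn)$ is its space of points, and $\kappa : \cE(\fn) \to \cW$ is the weight map. A point is \emph{classical} if its weight is a dominant algebraic character times a character of finite order.
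\end{definition}

By the control theorem, the fibre of $C(\fn)$ at such a weight is ordinary cohomology of finite level with algebraic coefficients, so classical points are automorphic.

Let $\theta$ be the involution $(t_1, \dots, t_n) \mapsto (\bar t_n^{-1}, \dots, \bar t_1^{-1})$ of $T(K_p)$, and let $\cY \subseteq \cW$ be the identity component of its fixed locus. The codimension of $\cY$ is
\[ l_0 = (n-1)[F:\QQ] \ \text{ if $K$ is CM}, \qquad l_0 = \left\lfloor \tfrac{n-1}{2} \right\rfloor [F:\QQ] \ \text{ if $K = F$}. \]
A point or component is \emph{non-Eisenstein} if its residual Galois representation (Theorem \ref{known}) is absolutely irreducible. Hida's conjecture predicts that non-Eisenstein components have dimension $\dim\cY$. Our main results are the following.

\begin{theorem}\label{main}
Suppose $l_0 > 0$; that is, $K$ is CM, or $K$ is totally real and $n \ge 3$. For all but finitely many primes $p$, there are a tame level $\fn$ and a non-Eisenstein irreducible component of $\cE(\fn)$, of dimension at least $\dim\cW - l_0$, in which the classical points are not formally dense. In particular, they are dense in $\cE(\fn)$ for neither Zariski topology.
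\end{theorem}

\begin{theorem}\label{curves}
Suppose that $K$ is imaginary quadratic, $n = 2$ and $p$ is any prime; or that $K = \QQ$, $n = 3$ and $p$ is odd. As $\fn$ varies, there are infinitely many one-dimensional non-Eisenstein components of the spaces $\cE(\fn)$, with distinct images in $\cW$, each containing only finitely many classical points.
\end{theorem}

The one case excluded from Theorem \ref{main} is that of Hilbert modular forms, where Hida's families fill out weight space and do have dense classical points. We shall use the following known results. We write $\epsilon$ for the cyclotomic character, and normalise $\operatorname{Art}_v$ to send uniformisers to geometric Frobenius elements.

\begin{theorem}\label{known}
Each maximal ideal $\fm$ of $\TT(\fn)$ has an associated semisimple representation $\bar\rho$ of $G_K$ \textup{\cite[\S V.4]{Sch}}. Suppose that $\bar\rho$ is absolutely irreducible.
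\begin{enumerate}
\item \textup{(\cite[\S V.4]{Sch})} It has a continuous lift $\rho : G_K \to \GL_n(\TT(\fn)_\fm^{\mathrm{red}})$, unramified at the places $v$ used above, such that geometric Frobenius at $v$ has characteristic polynomial $P_v(X) = \sum_i (-1)^i (Nv)^{i(i-1)/2} T_{v,i} X^{n-i}$.
\item \textup{(\cite[Theorem 4.2]{NT1}, \cite[Theorem 6.23]{KT}, \cite[Theorem 2.4.10]{ACC})} The cohomology of the boundary of $X(\fn, r)$ vanishes at $\fm$. Classical points over $\fm$ come from cuspidal representations $\pi$, and occur only in cuspidal cohomology.
\item \textup{(\cite{Var})} At such a point, $\rho|_{G_{K_v}}$ corresponds to $\pi_v$ up to semisimplification for all $v \nmid p$, and is unramified if $\pi_v$ is.
\item \textup{(\cite[Theorem 1.2.1]{AHTW1})} At such a point and for $v \mid p$, the representation $\rho|_{G_{K_v}}$ is upper triangular with diagonal characters $\psi_{v,1}, \dots, \psi_{v,n}$, where
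\[ \psi_{v,i}(\operatorname{Art}_v u) = \epsilon(\operatorname{Art}_v u)^{1-i} \langle \diag(1, \dots, u, \dots, 1) \rangle \qquad (u \text{ in position } i). \]
\end{enumerate}
\end{theorem}

For (4), the reference gives the Hodge--Tate weights and the semisimplified Weil--Deligne representation, after a quadratic base change if $K = F$. Triangularity follows by weak admissibility, as in \cite[Theorem 2.4]{Tho1}. Under a genericity hypothesis, (4) is \cite[Corollary 5.5.2]{ACC}.

Henceforth everything is localised at a non-Eisenstein $\fm$. A point $x$ is determined by $\rho_x$ and the $\psi_{v,i}$. So omitting finitely many $T_{v,i}$ does not change the set of points, and we may compare eigenvarieties of different levels. By Clozel's purity lemma \cite[Lemme 4.9]{Clo}, the classical points are the special points of Proposition \ref{closure}, where $\cA \subseteq \cY$ is the set of dominant $\theta$-invariant algebraic weights.

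For a point $x$, let $\Lambda_x$ be the completion of $\Lambda[1/p]$ at $\kappa(x)$. We write $C(\fn)_x$ for the direct summand of $C(\fn) \otimes \Lambda_x$ belonging to $x$, and $C(\fn)_{x,\nu}$ for its part of sign $\nu$.

\section{Self-dual points}

A point is \emph{distinguished} if $\psi_{v,1}, \dots, \psi_{v,n}$ are distinct there for every $v \mid p$.

\begin{lemma}\label{flag}
Let $Z \subseteq \cE(\fn)$ be a reduced closed subspace in which the classical points are dense. Over $Z$, the representation $\rho$ is unramified outside $p\fn$. Near a distinguished point, $\rho|_{G_{K_v}}$ preserves a full flag with graded characters $\psi_{v,1}, \dots, \psi_{v,n}$.
\end{lemma}

\begin{proof}
The first claim holds by density. So do the identities $\tr\rho(g) = \sum_i \psi_{v,i}(g)$ and
\[ (\rho(g_1) - \psi_{v,1}(g_1)) \cdots (\rho(g_n) - \psi_{v,n}(g_n)) = 0, \]
which extend by linearity to the group algebra of $G_{K_v}$. Choose $a$ in this algebra such that the $\psi_{v,i}(a)$ are distinct at the given point. Nearby there are polynomials $e_i$ in $a$ with $\psi_{v,k}(e_i) = \delta_{ik}$, and the $\rho(e_i)$ are orthogonal idempotents of rank one. For $j \le i$, take $g_k = e_i$ for $k < i$, $g_i = g$, and $g_k = e_j$ for $k > i$. We obtain $\rho(e_i)(\rho(g) - \psi_{v,i}(g))\rho(e_j) = 0$, as required.
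\end{proof}

Let $c \in G_F$ be a complex conjugation if $K$ is CM, and let $c = 1$ otherwise. Call $x$ \emph{self-dual} if its character of $T(K_p)$ is $\theta$-invariant and there is a non-degenerate bilinear form with
\[ (\rho_x(g)u, \rho_x(cgc)u') = \epsilon(g)^{1-n} (u, u'). \]
The form is unique up to a scalar, hence symmetric or alternating. Let $X \mapsto X^*$ be its adjoint involution. We define a representation $W_x$ of $G_F$ as follows. If $K$ is CM, it is $\ad^0\rho_x$, with $c$ acting by $X \mapsto X^*$. If $K = F$, it is $\{X \in \ad^0\rho_x : X^* = X\}$. The trace form identifies $W_x$ with its dual.

Suppose $x$ is also distinguished. Then the flags at $v$ and $\bar v$ are dual, so the upper triangular and the strictly upper triangular matrices define $G_{F_v}$-stable subspaces $W_v^0 \supseteq W_v^1$ of $W = W_x$, for each $v \mid p$. Let $S$ be a finite set of places of $F$, containing those which ramify in $K$ or lie below a factor of $p\fn\infty$. Let
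\[ \Sel^1_S(W) \subseteq \Sel^0_S(W) \subseteq H^1(G_{F,S}, W) \]
be the following subspaces. A class lies in $\Sel^0_S$ if at each $v \mid p$ it comes from $H^1(F_v, W^0_v)$. It lies in $\Sel^1_S$ if, in addition, its image in $H^1(F_v, W^0_v/W^1_v)$ is unramified. There is no condition at the other places of $S$.

\begin{proposition}\label{rigid}
Let $Z \subseteq \cE(\fn)$ be an irreducible closed subspace in which the classical points are dense, and let $x \in Z$ be self-dual and distinguished. Suppose that either
\begin{enumerate}
\item $\Sel^0_S(W_x) = 0$, or
\item $\Sel^1_S(W_x) = 0$ and $\kappa(Z) \subseteq \cY$.
\end{enumerate}
Then every point of $Z$ is self-dual.
\end{proposition}

\begin{proof}
Let $B$ be the completed local ring of $Z$ at $x$; it contains the coordinate ring of $Z$. Over $B$, put $\rho^\theta(g) = \epsilon(g)^{1-n} (\rho(cgc)^*)^{-1}$. This is another lift of $\rho_x$. By Lemma \ref{flag} it is triangular at each $v \mid p$, with the characters $\psi^\theta_{v,i}$ obtained from $\psi_{v,i}$ by replacing $\langle t \rangle$ by $\langle \theta t \rangle$.

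Let $I' \subset I$ be proper ideals of finite codimension in $B$ with $I/I' \cong E$, and suppose $\rho^\theta \equiv \rho \bmod I$. Then $\rho^\theta \equiv (1 + z)\rho \bmod I'$ for a cocycle $z$. It has trace zero, since both determinants equal $\epsilon^{-n(n-1)/2}$. Applying $\theta$ again gives $z(g) = z(cgc)^*$, so $z$ defines a class in $H^1(G_{F,S}, W_x)$.

As $x$ is distinguished, the two flags at $v$ agree modulo $I$. After changing $z|_{G_{K_v}}$ by a coboundary, it is therefore upper triangular with diagonal entries $\psi^\theta_{v,i}/\psi_{v,i} - 1$. So its class lies in $\Sel^0_S$. If $\kappa(Z) \subseteq \cY$, these additive characters vanish on an open subgroup of inertia, hence on inertia, and the class lies in $\Sel^1_S$.

In either case $z(g) = X - gX$ for some $X$. After conjugating $\rho$ by $1 + X/2$, we have $\rho^\theta \equiv \rho \bmod I'$. By induction $\tr\rho^\theta = \tr\rho$ and $\psi^\theta_{v,i} = \psi_{v,i}$ in $B$.
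\end{proof}

\section{A base point}\label{base}

If $K$ is CM, put $M = K$. Otherwise put $M = FM_0$, where $M_0$ is an imaginary quadratic field in which $p$ splits. Let $\eta$ be the quadratic character of $M/F$. For an ordinary Hilbert newform $f$ over $F$ of parallel weight $2$ and trivial character, normalised so that $\det\rho_f = \epsilon^{-1}$, put
\[ W_j = \Sym^{2j}\rho_f \otimes \epsilon^j\eta^j \qquad (j \ge 1). \]
Each complex conjugation fixes a subspace of $W_j$ of dimension $j + 1$. At $v \mid p$, an open subgroup of inertia acts on the graded pieces of $W_j$ by $\epsilon^j, \dots, \epsilon^{-j}$. We let $W^0_{j,v}$ and $W^1_{j,v}$ be the steps with exponents $\ge 0$ and $\ge 1$, and define Selmer groups as before.

\begin{proposition}\label{hilbert}
If $p$ is large in terms of $K$ and $n$, there is such an $f$, of level prime to $p$, with $\bar\rho_f(G_M) = \GL_2(\FF_p)$ and $\Sel^0_S(W_j) = 0$ for $1 \le j < n$ and all $S$.
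\end{proposition}

\begin{proof}
\emph{Step 1: the residual representation.} We may assume that $p$ is unramified in $M$. By Deuring's theorem there is an elliptic curve over $\FF_p$ with trace of Frobenius $2$. Lift a short Weierstrass equation for it to one with integer coefficients in $[0, 5p)$ and nodal reduction at $5$. This gives a curve $A/\QQ$ of discriminant $O(p^3)$. For large $p$, every pole of $j(A)$ at a place of $F$ has order less than $p$.

The module $A[p]$ is irreducible \cite{Maz}, and inertia at $5$ supplies a transvection, so the image of $G_\QQ$ is $\GL_2(\FF_p)$. The image of $G_M$ has index less than $p$ and surjective determinant, so it is also $\GL_2(\FF_p)$. Define $\bar W_j$ from $A[p]$ as above, and put $L = M(A[p])$. The modules $\bar W_j$ and $\bar W_j(1)$, for $1 \le j < n$, are absolutely irreducible and pairwise non-isomorphic. They have trivial $H^1$ over $\Gal(L/F)$, because $H^1(\SL_2(\FF_p), \Sym^k) = 0$ for $k < p - 3$.

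\emph{Step 2: local conditions.} Call a prime $\fr$ of $F$ \emph{admissible} if it is unramified in $L$ with arithmetic Frobenius $\sigma_0 = \diag(2, 1) \in \Gal(L/M)$. Then
\[ H^1(F_\fr, \bar W_j) = H^1(F_\fr, \FF_p) \oplus H^1(F_\fr, \mu_p) \]
is the sum of the unramified line and a second line, which we call the Steinberg line.

For a finite set $\Sigma$ of admissible primes, consider the Selmer group of $\bar W_j$ defined by the Steinberg line on $\Sigma$, by $H^1(F_v, \bar W^0_{j,v})$ at $v \mid p$, and by the unramified classes elsewhere. Let $h_j(\Sigma)$ be its dimension. At $v \mid p$ we have $H^0(F_v, \bar W_j/\bar W^0_{j,v}) = 0$. We also have $H^2(F_v, \bar W^0_{j,v}) = 0$, since $4^{[F_v : \QQ_p]} \not\equiv \pm 1 \bmod p$ prevents any graded piece from being $\mu_p$. So the condition at $v$ has dimension $\dim H^0(F_v, \bar W_j) + (j+1)[F_v : \QQ_p]$. By the Greenberg--Wiles formula, the dual Selmer group also has dimension $h_j(\Sigma)$.

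Let $H_j \subseteq H^1(F, \bar W_j)$ and $H'_j \subseteq H^1(F, \bar W_j(1))$ be finite-dimensional subspaces. The $\sigma_0$-coinvariants of each module form a line. So evaluation at the Frobenius of an admissible prime $\fr$, at which these classes are unramified, gives linear forms $\lambda_j$ on $H_j$ and $\lambda'_j$ on $H'_j$. By Step 1, the map
\[ G_L \to \prod_j \Hom(H_j, \bar W_j) \times \Hom(H_j', \bar W_j(1)) \]
is surjective. By Chebotarev's theorem we can thus prescribe all the $\lambda_j$ and $\lambda_j'$ at will. We always take $H_j$ and $H'_j$ to contain all the classes under discussion.

\emph{Step 3: there is a set $\Sigma$ with $h_j(\Sigma) = 0$ for all $j$.} Adding a prime $\fr$ increases $h_j$ by at most one. Suppose that $\lambda_j$ and $\lambda'_j$ are non-zero on the Selmer group and the dual Selmer group. Then reciprocity shows that relaxing the condition at $\fr$ gives no new classes, so the new Selmer group is $\ker\lambda_j$ and $h_j$ drops by one. We can therefore find sets $\Sigma_1 \subsetneq \dots \subsetneq \Sigma_n$ with $h_j(\Sigma_\alpha) \le 1$ for all $j$ and $\alpha$.

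We shall choose one more prime $\fr$ so that, for each $j$, at most one $\alpha$ has $h_j(\Sigma_\alpha \cup \{\fr\}) \neq 0$. This suffices, as there are only $n - 1$ values of $j$. Fix $j$ and omit it from the notation. If $h(\Sigma_\alpha) = 1$, we have just seen that $h(\Sigma_\alpha \cup \{\fr\}) = 0$ unless a certain non-zero bilinear form in $(\lambda, \lambda')$ vanishes.

Now suppose $h(\Sigma_\alpha) = h(\Sigma_\beta) = 0$, with $\alpha < \beta$. Put $D = \Sigma_\beta \setminus \Sigma_\alpha$, and write $\bigoplus_{v \in D} H^1(F_v, \bar W) = N_\alpha \oplus N_\beta$ for the decomposition into unramified and Steinberg parts. Let $P$ and $P'$ be the Selmer and dual Selmer groups for $\Sigma_\alpha$ with the conditions at $D$ removed. Both inject into the local cohomology at $D$. By Poitou--Tate duality they are exact annihilators there, and $P$ is complementary to each of $N_\alpha$ and $N_\beta$. So there are unique $u_\alpha \in N_\alpha$ and $u_\beta \in N_\beta$ inducing the form $-\lambda'$ on $P'$. Their difference $\Phi(\lambda')$ lies in $P$, and $\Phi$ is a non-zero linear map independent of $\fr$.

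Suppose the Selmer groups for $\Sigma_\alpha \cup \{\fr\}$ and $\Sigma_\beta \cup \{\fr\}$ contain non-zero classes $z_\alpha$ and $z_\beta$. Both are ramified at $\fr$. Scale them to have the same restriction at $\fr$, whose pairing with each $y \in P'$ is $\lambda'(y)$. By reciprocity their restrictions at $D$ are $u_\alpha$ and $u_\beta$. Hence $z_\alpha - z_\beta = \Phi(\lambda')$. This class vanishes at $\fr$, so $\lambda(\Phi(\lambda')) = 0$.

It is thus enough to choose $(\lambda, \lambda')$ outside the zeros of at most $n(n+1)/2$ non-zero bilinear forms. This is possible if $p > n(n+1)$.

\emph{Step 4: lifting.} The curve $A$ is modular over $F$, by modularity over $\QQ$ and base change \cite{Die}. By \cite[Corollary 3.1.7]{Gee}, $A[p]$ has a modular lift of parallel weight $2$ and trivial character which lies on prescribed components of the local deformation rings. We prescribe the Steinberg component on $\Sigma$, and the component of $A$ everywhere else. Let $f$ be the resulting newform, and $W_\cO \subseteq W_j$ the natural lattice.

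A non-zero element of $\Sel^0_S(W_j)$ can be scaled to a class $z \in H^1(G_{F,S}, W_\cO)$ with non-zero reduction. We check that this reduction satisfies the conditions of Step 2, which contradicts Step 3.

At $v \mid p$, it does so because $H^1(F_v, W_\cO/W^0_{\cO,v})$ is torsion-free. At a place $v \nmid p$ outside $\Sigma$, the restriction of $z$ to inertia is torsion, since $H^0(F_v, W_j(1)) = 0$ by purity. Moreover $H^1(I_v, W_\cO)$ is torsion-free, since $W_j$ and $\bar W_j$ have inertial invariants of the same dimension: either inertia acts through a group of order prime to $p$, or up to a quadratic twist it acts on both by regular unipotent elements. So $z$ is unramified at $v$. At $\fr \in \Sigma$, the lattice has graded pieces $\cO(j), \dots, \cO(-j)$ and regular monodromy, so $H^1(F_\fr, W_\cO)$ is torsion. The quotient with pieces $\cO, \dots, \cO(-j)$ has $H^1 = \Hom(G_{F_\fr}, \cO)$, which is torsion-free. So $z$ comes from the pieces $\cO(j), \dots, \cO(1)$, and its reduction lies in the Steinberg line.
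\end{proof}

For Theorem \ref{main} we take $f$ as in this proposition. For Theorem \ref{curves} we take $f$ attached to a non-CM elliptic curve over $\QQ$, with good ordinary reduction at $p$, such that $\bar\rho_f(G_M) \supseteq \SL_2(\FF_p)$. Such curves exist by Hilbert's irreducibility theorem with weak approximation.

Outside the even case, let $\pi$ be the base change to $K$ of $\Sym^{n-1} f$ \cite{NT2, AC}. In the even case write $n = 2m$, so $m \ge 2$. Choose a Hecke character of $M_0$, unramified at $p$, with infinity type $z/|z|$, whose restriction to $\mathbb{A}_\QQ^\times$ is the quadratic character of $M_0$. Let $\xi$ be its base change to $M$, and let $\pi$ be the automorphic induction to $F$ of $(\Sym^{m-1} f)_M \otimes \xi^m$. Its central character is $\eta^{m^2 + m} = 1$, and $\pi \otimes \eta \cong \pi$. Its Galois representation is
\[ \Sym^{m-1}\rho_f \otimes \Ind_M^F \chi^m, \]
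where $\chi$ is a character of $G_M$ whose product with its conjugate is $\epsilon^{-1}$, and which is unramified at one of each conjugate pair of places above $p$.

In all cases $\pi$ is cuspidal, cohomological of weight zero, and unramified and ordinary at $p$, and $\pi^c \cong \pi^\vee$. Its residual representation is absolutely irreducible; in the even case, inertia at $p$ distinguishes the two summands over $M$. From now on $\fn$ is the conductor of $\pi$, and $x_0 \in \cE(\fn)$ is the corresponding point. It is self-dual and distinguished, and $\kappa(x_0) = 1$.

\begin{proposition}\label{selmer}
We have $W_{x_0} = \bigoplus_j W_j \oplus W'$, where $j$ runs over a subset of $\{1, \dots, n-1\}$. Here $W' = 0$ outside the even case; in the even case, $W'$ consists of endomorphisms exchanging the two summands of $\rho_{x_0}|_{G_M}$. We have $\Sel^1_S(W_{x_0}) = 0$, and in the setting of Theorem \ref{main} also $\Sel^0_S(W_{x_0}) = 0$.
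\end{proposition}

\begin{proof}
On the endomorphisms of a symmetric power, the adjoint involution for the natural form acts on the summand $\Sym^{2j}$ by $(-1)^j$. In the even case the two summands over $M$ are isotropic, so the operator $D$ which is $1$ on one and $-1$ on the other has $D^* = -D$; and $G_F$ acts on $D$ by $\eta$. This gives the decomposition.

A class in $\Sel^1_S$ defines an extension which is ordinary at $p$, hence de Rham. By purity it lies in the Bloch--Kato group $H^1_f$. In the setting of Theorem \ref{curves}, we conclude by \cite[\S 5]{AHTW2}: for a non-CM elliptic curve over a CM field and any $p$, the adjoint representation of each symmetric power has $H^1_f = 0$.

In the setting of Theorem \ref{main} it remains to treat $W'$, for which $\Sel^0_S = \Sel^1_S$. The form $(u, Du')$ is the polarisation of $\rho_{x_0}$ corresponding to $\pi \cong \pi^\vee \otimes \eta$, and $W'$ is a direct summand of the Lie algebra $\mathfrak{gs}$ of its similitude group. Since $\rho_{x_0}$ is irreducible over $F(\zeta_{p^\infty})$, we have $H^1_f(F, \mathfrak{gs}) = 0$ by \cite[Theorem 6.2]{Tho2}.
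\end{proof}

\section{The self-dual family}

Let $\mathfrak{g} = \mathfrak{k} \oplus \mathfrak{p}$ be the Cartan decomposition. The new vectors and the ordinary vectors in the local components of $\pi$ form lines. So for each sign $\nu$, the closed fibre of $C(\fn)_{x_0,\nu}$ has cohomology
\begin{equation}\label{fibre}
H^i(\mathfrak{g}, K_\infty^\circ; \pi_\infty)_\nu = \Hom_{K_\infty^\circ}(\wedge^i\mathfrak{p}, \pi_\infty)_\nu.
\end{equation}
These spaces have dimensions $\binom{l_0}{0}, \dots, \binom{l_0}{l_0}$ in $l_0 + 1$ consecutive degrees, and vanish otherwise. Only one $K_\infty$-type of $\pi_\infty$ contributes, and it has multiplicity one (\cite[Lemme 3.14]{Clo}, \cite{VZ}).

By \cite[Lemma 6.2]{CG} (see also Newton's appendix to \cite{Han}), every component of $\cE(\fn)$ through $x_0$ has dimension at least $\dim\cY$. If they all have this dimension, the same lemma shows that $C(\fn)_{x_0}$ has cohomology only in the top degree.

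In the setting of Theorem \ref{curves} they do all have this dimension, since $l_0 = \dim\cY = 1$ and purity prevents a component from mapping onto $\cW$. In the setting of Theorem \ref{main}, Propositions \ref{rigid}(1) and \ref{selmer} show that a component through $x_0$ with dense classical points lies over $\cY$. Any component through $x_0$ not lying over $\cY$ would thus prove the theorem, and we may make the following assumption.

\begin{assumption}
In the setting of Theorem \ref{main}, every component of $\cE(\fn)$ through $x_0$ lies over $\cY$.
\end{assumption}

If $\kappa(x) \in \cY$, let $\fy$ be the prime of $\Lambda_x$ defining $\cY$. The \emph{Euler characteristic} of a complex with cohomology of finite length is the alternating sum of the lengths.

\begin{proposition}\label{family}
There is a component $X_0$ of $\cE(\fn)$ through $x_0$, with $\kappa(X_0) = \cY$, all of whose points are self-dual. There is a rigid neighbourhood $\Omega$ of $x_0$ in $X_0$, consisting of distinguished points, such that:
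\begin{enumerate}
\item $\kappa$ identifies $\Omega$ with a polydisc in $\cY$, and no other component meets $\Omega \setminus \{x_0\}$;
\item for $x \in \Omega$ and each sign $\nu$, the localisation of $C(\fn)_{x,\nu}$ at $\fy$ has odd Euler characteristic.
\end{enumerate}
\end{proposition}

\begin{proof}
By the above, $C(\fn)_{x_0,\nu}$ is a shift of a cyclic module $H = \Lambda_{x_0}/I$ of codimension $l_0$, and the spaces \eqref{fibre} are the groups $\Tor_k(H, E)$.

For an ideal $\mathfrak{a}$, put $w_\mathfrak{a} = \diag(a, \dots, a, 1)$, where $a$ is an id\`ele generating $\mathfrak{a}$ and trivial at the other places. Let $w_0 \in G(K_p)$ be the antidiagonal permutation matrix. Since $\bar\fn = \fn$, the map $g \mapsto {}^t\bar g^{-1} w_\fn w_0$ acts on the spaces $X(\fn, r)$, compatibly in $r$. It preserves $\pi$, so it induces a $\theta$-semilinear automorphism $\Theta$ of $H$.

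At infinity this map is the Cartan involution, which is trivial on $K_\infty$ and is $-1$ on $\mathfrak{p}$. The corresponding operator on $\pi_\infty$ is a scalar on the contributing $K_\infty$-type. So $\Theta$ acts on \eqref{fibre} by a constant times $(-1)^i$. Since $\Tor_1(H, E) = (I \otimes E) \otimes \Tor_0(H, E)$ canonically, $\theta$ acts by $-1$ on the $l_0$-dimensional space $I \otimes_{\Lambda_{x_0}} E$. Hence
\[ I = (f_1, \dots, f_{l_0}), \qquad \theta f_i = -f_i. \]
In particular $I \subseteq \fy$, and $\fy$ is a minimal prime of $I$.

In logarithmic coordinates, the completion of $\Lambda_{x_0}$ at $\fy$ is $B = k\llbracket u_1, \dots, u_{l_0} \rrbracket$, where $\theta$ fixes the field $k$ and negates the $u_i$. We compute the alternating trace of $\theta$ on $\Tor^B_*(B/I, k)$ from the Koszul complexes on the $u_i$ and on the $f_i$. This gives $2^{l_0} \tr(\theta \mid B/I) = 2^{l_0}$. An involution of trace $1$ acts on a space of odd dimension, so $B/I$ has odd length.

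As $H$ is cyclic, the Hecke operators act on it through $\Lambda_{x_0}/I$. Each sign therefore gives a section of $\kappa$ over a small polydisc in $\cY$. These sections agree at the dominant algebraic weights, because a cuspidal point occurs with every sign. So they coincide. Let $\Omega$ be their image and $X_0$ the component containing it.

Under the Assumption, no other component passes through $x_0$. In the setting of Theorem \ref{curves}, the other components meet the curve $X_0$ in a finite set. So (1) holds after shrinking $\Omega$. The number in (2) is the Euler characteristic at the generic point of $X_0$, so it does not depend on $x$, and we have computed it at $x_0$. Finally, $\cA$ is dense in $\cY$, so the classical points are dense in $X_0$ and Proposition \ref{rigid}(2) applies.
\end{proof}

\begin{proposition}\label{prime}
Arbitrarily close to $x_0$ there are points $x \in \Omega \setminus \{x_0\}$ admitting a prime $\fq$ of $K$ with the following properties. Its norm $q$ is prime to $p \cdot N\fn \cdot \operatorname{disc} K$, it lies over a prime $\fq_F$ of $F$ which splits in $M$, and:
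\begin{enumerate}
\item the roots $\alpha_1, \dots, \alpha_n$ of $P_\fq$ are distinct at $x$; the function $\alpha_2 - q\alpha_1$ vanishes at $x$ with non-zero differential along $\Omega$; and $\alpha_i(x) \ne q\alpha_1(x)$ for $i > 2$;
\item if $K = F$, then $\alpha_i(x)^2 \neq q^n$ for all $i$;
\item $\Sel^1_{S \cup \{\fq_F\}}(W_x) = 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda_0 \in \cA$ be the sum of the positive roots, over all embeddings of $K$. The weights $\lambda_0^s$, for small $s$, define a disc in $\Omega$. Let $R$ be its affinoid algebra. We shrink the disc freely. By Lemma \ref{flag} and Proposition \ref{family}, the $W_x$ and their filtrations form a family $W$ over $R$.

\emph{Dual classes.} We use the finiteness, base change and duality theorems for Galois cohomology over $R$ \cite{Nek, Pot}. For $v \mid p$, let $D_v$ be the homotopy fibre product of $R\Gamma(F_v, W^0_v)$ and the unramified cohomology complex of $W^0_v/W^1_v$ over $R\Gamma(F_v, W_v^0/W_v^1)$. For the other finite $v \in S$, let $D_v = R\Gamma(F_v, W)$. Let $\cS$ be the Selmer complex with these local conditions. It is perfect, and $H^0(\cS_x) = 0$ and $H^1(\cS_x) = \Sel^1_S(W_x)$. By Proposition \ref{selmer}, we may assume that $\Sel^1_S(W_x) = 0$ on the whole disc.

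By Poitou--Tate duality, $\cS' = \RHom(\cS, R)[-3]$ maps to $R\Gamma(G_{F,S}, W(1))$, with cone $\bigoplus_v \RHom(D_v, R)[-2]$. So classes coming from $H^1(\cS'_x)$ are orthogonal to the local conditions on $S$. Since $H^2(\cS'_{x_0}) = 0$, the map $H^1(\cS') \to H^1(\cS'_{x_0})$ is surjective.

The summand of $\cS_{x_0}$ belonging to $W_j$ has Euler characteristic $(j+1)[F:\QQ] - j[F:\QQ] > 0$. So its $H^2$ is non-zero, and so is the corresponding summand of $H^1(\cS'_{x_0})$. The latter injects into $H^1(F, W_j(1))$, because purity gives $H^2(D_v) = 0$ at $x_0$ for all $v$. For each $j$ in Proposition \ref{selmer}, we thus get a class $y_j \in H^1(\cS')$ whose value at $x_0$ is a non-zero element of $H^1(F, W_j(1))$.

\emph{An element of $G_M$.} We claim that some $\sigma \in G_M$ has the following properties. Here $\beta_1, \dots, \beta_n \in R$ are the eigenvalues of $\rho(\sigma)$.
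\begin{enumerate}
\item[(a)] The $\beta_i(x_0)$ are distinct. The function $\beta_1 - \epsilon(\sigma)\beta_i$ has a simple zero at $x_0$ for $i = 2$, and does not vanish there for $i > 2$.
\item[(b)] If $K = F$, then $\beta_i(x_0)^2 \neq \epsilon(\sigma)^{-n}$ for all $i$.
\item[(c)] The $y_j(\sigma)$ span $W_{x_0}(1)/(\sigma - 1)$.
\end{enumerate}

Start with $\sigma$ in a small open subgroup of an inertia group above $p$, such that $t = \epsilon(\sigma)$ has infinite order. Then $\beta_i(x_0) = t^{1-i}$ and $\beta_1/\beta_2 = t^{1 + 2s}$, so (a) holds. If $n$ is odd, (b) holds too. Condition (a) persists when $\sigma$ is multiplied by an element of $G_M \cap \ker\rho_f$ close to $1$.

In the even case, $\chi$ has infinite image on $G_M \cap \ker\rho_f$. Indeed, $f$ is not CM, so every character of $\rho_f(G_M)$ factors through $\epsilon$ up to finite order; and $\chi$ does not, in view of its ramification at $p$. By such a multiplication we can therefore replace the eigenvalues at $x_0$ by $ut^{-i}$ and $u^{-1}t^{-m-i}$, for $0 \le i < m$, with $u$ outside any given finite set. So we can arrange that (b) holds and that $W'(1)/(\sigma - 1) = 0$.

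Now let $N = G_M \cap \ker\rho_f$, intersected with $\ker\chi$ in the even case. The $p$-adic Lie group $G_F/N$ has reductive Lie algebra, which acts irreducibly and non-trivially on $W_j(1)$. Hence $H^1(G_F/N, W_j(1)) = 0$, so $y_j(N)$ spans $W_j(1)$. The homomorphism from $N$ to the line $W_j(1)/(\sigma - 1)$ given by $y_j$ is thus non-zero, and its fibres are nowhere dense. As $y_j(h\sigma) = y_j(h) + y_j(\sigma)$ at $x_0$, we achieve (c) by replacing $\sigma$ by $h\sigma$, for a suitable $h \in N$ close to $1$. This proves the claim.

\emph{The prime.} Choose a prime of $M$ of degree one, over a large rational prime $q$, with an arithmetic Frobenius element $\sigma'$ close to $\sigma$. Let $\fq$ be the prime of $K$ below it. Then $\epsilon(\sigma') = q$, and the eigenvalues of $\rho(\sigma')$ are the $\alpha_i^{-1}$. By Hensel's lemma they lie in $R$ and are close to the $\beta_i$. So $\alpha_2 - q\alpha_1$ has a simple zero $x$ on the disc, which tends to $x_0$ as $\sigma' \to \sigma$. We have $x \ne x_0$, since $\pi_\fq$ is unramified and generic.

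The remaining conditions in (a)--(c) are open, so they hold for $(x, \sigma')$. This gives (1) and (2), and shows that the $y_j$ span the unramified part of $H^1(F_{\fq_F}, W_x(1))$. By reciprocity, a class in $\Sel^1_{S \cup \{\fq_F\}}(W_x)$ is orthogonal to every $y_j$ at $\fq_F$. It is therefore unramified there, and lies in $\Sel^1_S(W_x) = 0$.
\end{proof}

\section{Raising the level}

Let $x$ and $\fq$ be as in Proposition \ref{prime}. A level structure of type $U_0(\fq)$ is a pair of lattices $L \supset L'$ of index $q$. Let $d_0, d_1 : X(\fn\fq, r) \to X(\fn, r)$ be the maps which retain $L$ and $L'$ respectively. Let $U_\fq$ be the Hecke operator attached to $\diag(1, \dots, 1, \varpi_\fq)$. It sums over the pairs $L' \supset L''$ with $L/L''$ cyclic.

So $d_{0*} U_\fq^k d_1^*$ sums over the sublattices with cyclic quotient of length $k + 1$. By Macdonald's formula for the Satake transform \cite[III.2 and V.3]{Mac},
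\begin{equation}\label{satake}
d_{0*} U_\fq^k d_1^* = \sum_{i=1}^n c_i \alpha_i^k, \qquad c_i = \alpha_i \prod_{j \neq i} \frac{\alpha_i - q^{-1}\alpha_j}{\alpha_i - \alpha_j}.
\end{equation}

\begin{lemma}\label{old}
The support of the cone of $(U_\fq^k d_1^*)_{0 \le k < n} : C(\fn)^n \to C(\fn\fq)$ contains no classical point which is unramified at $\fq$.
\end{lemma}

\begin{proof}
By \eqref{satake}, the matrix $(d_{0*} U_\fq^{k+l} d_1^*)_{0 \le k, l < n}$ has determinant
\[ \pm\prod_i \alpha_i \prod_{i \neq j}(\alpha_i - q^{-1}\alpha_j). \]
This is non-zero on an unramified generic representation. The $U_0(\fq)$-invariants of such a representation have dimension $n$. So the map is an isomorphism on the cohomology of the fibres at the given point, and Nakayama's lemma applies.
\end{proof}

In the even case we need some further operators. Let $K_\fn = \prod_{v \mid \fn} K_v$. Let $\varphi$ be a compactly supported $\ZZ$-valued function on $G(K_\fn)$, with $\varphi(ugu') = \eta(\det u)\varphi(g)$ for $u, u'$ in the level subgroup. Define $\omega_\varphi$ to be convolution by $\varphi$, followed by multiplication by the function $\eta \circ \det$. As $\eta$ is unramified outside $\fn$, it acts on $C(\fn)$ and $C(\fn\fq)$. It takes the sign $\nu$ to $\nu\,\sgn$, and $\omega_\varphi T_{v,i} = \eta(v)^i T_{v,i} \omega_\varphi$. It commutes with the $\langle t \rangle$, $U_\fq$, $d_{0*}$ and $d_1^*$, because $\fq$ and the primes above $p$ split in $M$. Put $\varphi'(g) = \eta(\det g)\,\varphi(w_\fn^{-1} \, {}^t g \, w_\fn)$; the map $\varphi \mapsto \varphi'$ is an involution.

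\begin{lemma}\label{duality}
Let $d = \dim X(\fn, r)$. For $\mathfrak{a} = \fn$ and $\mathfrak{a} = \fn\fq$ there are isomorphisms
\[ C(\mathfrak{a}) \cong \RHom_\Lambda(C(\mathfrak{a}), \Lambda)[-d] \]
for which the operators $T_{v,i}$, $\langle t \rangle$ and $U_\fq$ are self-adjoint, and $d_1^*$ is adjoint to $d_{0*}$. In the even case, the signs $\nu$ and $\nu\,\sgn$ are dual, and $\omega_\varphi$ is adjoint to $\pm\omega_{\varphi'}$.
\end{lemma}

\begin{proof}
Let $w$ be the product of $w_\mathfrak{a}$ and $\diag(p^{r(n-1)}, \dots, p^r, 1) \in G(K_p)$. The map $\tau : g \mapsto {}^t g^{-1} w$ acts on $X(\mathfrak{a}, r)$; this is the reason for our choice of $J_r$. By Theorem \ref{known}(2) we may ignore the boundary, so Poincar\'e duality composed with $\tau$ is a self-duality at level $r$.

The adjoint of translation by $h$ is translation by $w^{-1} \, {}^t h \, w$. Hence the double cosets of diagonal matrices are self-adjoint. The duality therefore restricts to a $\Lambda_r$-linear self-duality of the ordinary part, and the $\cO/p^r$-dual of a $\Lambda_r$-module is its $\Lambda_r$-dual. The claim about $\omega_\varphi$ follows from the same formula. The claim about $d_1^*$ follows from $d_1\tau = \tau d_0$. The claim about signs holds because $K_\infty$ acts on the orientation by $\sgn$.

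For each $r$, the pairs of isomorphisms over $\Lambda_r$ with the stated properties thus form a non-empty finite set, and these sets form an inverse system. Morphisms between perfect complexes over $\Lambda$ are inverse limits of morphisms over the $\Lambda_r$. So any element of the inverse limit is as required.
\end{proof}

\begin{proposition}\label{raising}
If $x$ is close enough to $x_0$, it lies on a component $X_1 \neq X_0$ of $\cE(\fn\fq)$ with $\dim X_1 \ge \dim\cY$.
\end{proposition}

\begin{proof}
We begin with a preparation in the even case. Since $\pi \otimes \eta = \pi$ and $\pi$ is irreducible, some $\omega_\varphi$ is non-zero on the new vector. We may take $\varphi' = \pm\varphi$. Then $\omega = \omega_\varphi$ is self-adjoint up to sign, and is invertible on $C(\fn)_{x_0}$. Modulo nilpotents, the Hecke operators act there through $\Lambda_{x_0}$, which commutes with $\omega$. So $T_{v,i} = \eta(v)^i T_{v,i}$ on $X_0$, and $\omega$ preserves the summands belonging to $x$ at both levels. We take $x$ so close to $x_0$ that $\omega^2$ is invertible on $C(\fn)_x$.

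Let $e_i$ be the idempotent of $C(\fn\fq)_x$ on whose image $U_\fq - \alpha_i(x)$ is topologically nilpotent and, in the even case, $\omega^2$ is invertible. It is self-adjoint. For each sign $\nu$, consider the maps
\[ C(\fn)_{x,\nu} \xrightarrow{\ u_\nu = e_1 d_1^*\ } e_1 C(\fn\fq)_{x,\nu} \xrightarrow{\ u'_\nu = d_{0*}\ } C(\fn)_{x,\nu}. \]
The idempotents for $U_\fq$ are limits of polynomials in $U_\fq$. So \eqref{satake} shows that $d_{0*} e_i d_1^*$ acts on cohomology by $c_i$. By Proposition \ref{prime}(1), $c_1$ defines a regular parameter of $\Lambda_x/\fy$. Let $\mathfrak{d} \supset \fy$ be the prime of $\Lambda_x$ which it cuts out.

Suppose there is no such $X_1$. The support of each of these complexes in $\operatorname{Spec}\Lambda_x$ then consists of $\cY$ and a set of smaller dimension. Lemma \ref{old} and its proof, applied at $x_0$, show that all the $c_i$ are invertible at $\fy$, and that each cohomology group of $C(\fn\fq)_{x,\nu}$ at $\fy$ is $n$ times as long as that of $C(\fn)_{x,\nu}$. Each of the $n$ maps $e_i d_1^*$ is split injective at $\fy$, so each is an isomorphism there onto the image of $e_i$. Hence the cones of $u_\nu$ and $u'_\nu$ have cohomology of finite length at $\mathfrak{d}$. Let $\ell_\nu$ and $\ell'_\nu$ be their Euler characteristics there.

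The sum $\ell_\nu + \ell'_\nu$ is the Euler characteristic at $\mathfrak{d}$ of the cone of $u'_\nu u_\nu$. As $c_1$ vanishes to order one along $\mathfrak{d}$, this is the Euler characteristic of $C(\fn)_{x,\nu}$ at $\fy$. It is odd by Proposition \ref{family}(2).

On the other hand, Lemma \ref{duality} shows that the cone of $u'_\nu$ is a shift of the dual of the cone of $u_\nu$, or of $u_{\nu\,\sgn}$ in the even case. In the even case $\omega$ identifies $u_{\nu\,\sgn}$ with $u_\nu$. Over a regular local ring, duality preserves Euler characteristics up to sign. So $\ell'_\nu = \pm\ell_\nu$ and the sum is even, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{curves}]
Let $X_1$ be as in Proposition \ref{raising}. It is not contained in $\cE(\fn)$, since $X_0$ is the only component of that space through $x$. So it lies in the support of the cone in Lemma \ref{old}, and all its classical points are ramified at $\fq$.

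Suppose the classical points are dense in $X_1$. Let $Z$ be a component of $X_1 \cap \kappa^{-1}(\cY)$ through $x$. By Proposition \ref{closure}(2), the classical points are dense in $Z$. By Propositions \ref{rigid}(2) and \ref{prime}(3), they are all self-dual.

If $K$ is CM this is impossible, as they are ramified at $\fq$ and unramified at $\bar\fq$. Suppose $K = F$. At a classical point of $Z$, the local component at $\fq$ is generic of conductor $\fq$ and has an Iwahori-fixed vector. So it is induced from unramified characters and one unramified twist of the Steinberg representation of $\GL_2$. Self-duality forces this twist to have order at most two. By Theorem \ref{known}(3), a lift of geometric Frobenius at $\fq$ then has an eigenvalue with square $q^n$. This is a closed condition, so it holds at $x$, contrary to Proposition \ref{prime}(2).

Thus the classical points are not dense in $X_1$, which proves Theorem \ref{main}. In the setting of Theorem \ref{curves}, purity shows that $X_1$ is a curve, so it has finitely many classical points. In particular $\kappa(X_1) \neq \cY$, so $\kappa(X_1) \cap \cY$ is a finite set containing $\kappa(x)$. Letting $x$ tend to $x_0$, we obtain infinitely many different curves $\kappa(X_1)$.
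\end{proof}

\begin{remark}
Loeffler \cite[\S 4]{Loe} pointed out that the existence of a Bianchi family with finitely many classical points, asserted in \cite{CM}, had not been established. Serban \cite{Ser1} established it for three families with $K = \QQ(\sqrt{-2})$ and $p = 3$. He combined a Manin--Mumford theorem with computations excluding formal subtori, and notes in \cite{Ser2} that no general method for the exclusion was known. Ash, Pollack and Stevens \cite{APS} found arithmetically rigid classes for $\GL_3/\QQ$, also by computation. Calegari and Mazur \cite{CM}, and later Childers \cite{Chi}, used auxiliary primes to construct families of \emph{Galois representations} with few automorphic points, without showing that these occur in an eigenvariety.
\end{remark}

\begin{remark}
Several of the methods have precedents. The auxiliary primes are Ramakrishna's \cite{Ram}, and using them to turn a family away from $\cY$ is the idea of \cite{CM}. The comparison of several sets of primes in \S\ref{base} is related to the two-prime argument of \cite{KLR}. Xiang \cite{Xia} constructed self-dual families from Lefschetz numbers. Level raising was proved for definite quaternionic eigenvarieties by Newton \cite{New}, and for Bianchi torsion classes by Calegari and Venkatesh \cite{CV}, in both cases through a form of Ihara's lemma. The parity argument which replaces that lemma here is in the spirit of Taylor's use of duality in \cite{Tay}. For fields containing no imaginary quadratic field, Theorem \ref{known} inherits the dependence of \cite{Sch} on the endoscopic classification.
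\end{remark}

\begin{remark}
One expects Theorem \ref{main} to hold for every prime, and over every number field for which $\PGL_n$ has no discrete series. We have not proved this. Large $p$ is needed for Proposition \ref{hilbert} and for residual irreducibility, and over other fields the Galois representations are not available. Nor do we prove the conjectures of \cite{CM} and \cite{APS}, which predict exactly which families have dense classical points.
\end{remark}

\end{document}
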